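\documentclass[12pt,a4paper]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\mf{\mathfrak}
\def\cN{\mathcal{N}}
\def\cC{\mathcal{C}}
\def\OO{\mathcal{O}}
\def\e{\mathbf{e}}
\def\Im{\operatorname{Im}}

\title[Partial compactifications of period domains]{Vanishing at Infinity and Griffiths' Conjecture on Partial Compactifications of Period Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

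\begin{abstract}
Let $X=\Gamma\backslash D$ be an arithmetic quotient of a period domain. Griffiths conjectured that $X$ has a partial compactification of Baily--Borel type to which all period maps on punctured polydiscs extend. We prove that in general no such space exists, either as a complex space or as a Hausdorff ringed space whose functions locally separate points. The counterexamples include the period domains of quintic surfaces and of Calabi--Yau threefolds with $h^{2,1}\geq2$. The main step is to show that a function of bounded spectrum on the rational points of a nilmanifold, analytic near one point, comes from the abelianization. No growth condition is needed.

For every $D$ we also construct a complex analytic partial compactification to which all period maps of rank one extend. Together, the two results decide the conjecture for all Hodge numbers $(1,a,a,1)$, and for all Hodge numbers of weight two other than $(2,2,2)$.
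\end{abstract}

\maketitle
\tableofcontents

\setcounter{section}{-1}

\section{Introduction}

Let $D$ be the period domain of Hodge structures of weight $w$, with Hodge numbers $h^{p,q}$, on a rational vector space $V$ polarized by a form $Q$. For an arithmetic subgroup $\Gamma$ of $G=\operatorname{Aut}(V,Q)$, write $X=\Gamma\backslash D$. A \emph{local period map} is a map
$$
\Phi:(\Delta^*)^k\times\Delta^l\longrightarrow X
$$
induced by a horizontal holomorphic map from the universal cover to $D$, equivariant under a homomorphism $\Z^k\to\Gamma$.

When $D$ is Hermitian symmetric, $X$ has the Baily--Borel compactification \cite{BB66}, and every local period map extends to it \cite{Bor72}. In 1970 Griffiths conjectured that an analogous \emph{partial} compactification exists for every $D$ \cite[(9.2)]{Gri70}; see the accounts in \cite{Cat74} and \cite[\S1.1]{BFMT}. Such a statement must ask for functions at the boundary, since continuity alone can be obtained by adding a single point. We formulate it as follows.

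\begin{conjecture*}[Griffiths]
There is a Hausdorff space $X^*$ containing $X$ as a dense open subset, with a sheaf of continuous functions that restricts to $\OO_X$ and locally separates points, such that every local period map extends to a morphism $\Delta^{k+l}\to X^*$.
\end{conjecture*}

Here local separation means that each point has a neighborhood whose points are separated by the sections over it. This holds if $X^*$ is a complex space. Our main theorem disproves the conjecture, and uses much less than it asks for.

\begin{theorem}[Theorem~\ref{main}]\label{intr main}
Assume one of the following:
\begin{enumerate}
\item[(a)] $w=2m$, $h^{m+1,m-1}\geq2$, $h^{m,m}\geq2$ and $\dim V\geq7$;
\item[(b)] $w=2m+1$, $h^{m+2,m-1}\geq1$ and $h^{m+1,m}\geq2$.
\end{enumerate}
Let $\iota:X\to X^*$ be a continuous map to a Hausdorff space such that $\iota\circ\Phi$ has a limit at the origin for every local period map $\Phi:(\Delta^*)^2\to X$. Then there is a nonconstant local period map $\phi:\Delta^*\to X$, with limit $c\in X^*$, such that for every open neighborhood $U$ of $c$:
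\begin{enumerate}
\item[(i)] every bounded holomorphic function on $\iota^{-1}(U)$ is constant along $\phi$ near the origin;
\item[(ii)] if the Hodge numbers are $(p,q,p)$ with $w=2$ and $q\geq p$, every such function is constant on the connected component of $\iota^{-1}(U)$ containing the end of $\phi$.
\end{enumerate}
\end{theorem}

Case (a) includes the primitive cohomology of quintic surfaces, of type $(4,44,4)$. Case (b) includes all Calabi--Yau threefolds with $h^{2,1}\geq2$.

Cattani \cite{Cat74} and Cattani--Kaplan \cite{CK77} treated the topological part of the conjecture in weight two, and obtained the extension of one-parameter period maps. Usui put complex structures on partial compactifications for a restricted class of degenerations \cite{Usu95}. Kato and Usui attached a logarithmic manifold to each fan of nilpotent cones \cite{KU09}. Their spaces have slits and are not complex spaces in general. Watanabe \cite{Wat08} and Deng \cite{Den21} showed that complete fans need not exist; Deng treats the types $(p,q,p)$ with $q\geq p\geq2$ and $(1,a,a,1)$ with $a\geq2$. Those results exclude one construction of $X^*$. Theorem~\ref{intr main} makes no assumption on how $X^*$ is built.

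Griffiths, Robles and Toledo proved that $X$ is not algebraic in the non-classical case \cite{GRT}, which leaves analytic partial compactifications open. Each individual period image is quasi-projective \cite{BBT23}, and Bakker, Filipazzi, Mauri and Tsimerman have given it a Baily--Borel compactification with the extension property \cite{BFMT}. By Theorem~\ref{intr main}, there is in general no ambient space that plays this role for all period maps at once.

The proof has an algebraic part and an analytic part. The algebraic part concerns the nilpotent elements that polarize a fixed Hodge--Tate limit. Two commuting elements that span a nilpotent cone must have the same limit in $X^*$. We show that a chain of such cones can leave every half-space (Proposition~\ref{full classes}).

If a function $f$ near $c$ had one Fourier expansion valid on all these cones, it would follow that $f$ is constant, much as in the Koecher principle. There are two difficulties. The monodromy group is not abelian. Moreover, $U$ is only known to contain countably many thin sectors, each starting at its own depth. So the Fourier coefficients of $f$ along a ray are defined only at the rational points of a nilmanifold, and they come with no uniform bound. The analytic part (Proposition~\ref{spectrum}) shows that they are automatically bounded and real analytic. We then average over the center. The bracket relations force every nontrivial component to vanish, and this yields the single expansion.

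Two parameters are necessary in Theorem~\ref{intr main}, as our second result shows.

\begin{theorem}[Theorem~\ref{rank one}]\label{intr rank one}
For every $D$ and $\Gamma$, there is a normal complex space $\widehat X$ containing $X$ as a dense Zariski open subset, such that every local period map of generic rank at most one extends holomorphically to $\widehat X$.
\end{theorem}

We obtain $\widehat X$ from the Kato--Usui space of rays by blowing up its slits infinitely often. The two theorems combine as follows.

\begin{corollary}[Corollary~\ref{classification}]
\leavevmode
\begin{enumerate}
\item[(i)] For Hodge numbers $(p,q,p)\neq(2,2,2)$, the conjecture holds if and only if $p\leq1$ or $q\leq1$.
\item[(ii)] For Hodge numbers $(1,a,a,1)$, it holds if and only if $a\leq1$.
\end{enumerate}
Whenever it holds in these cases, $X^*$ can be chosen to be a complex space.
\end{corollary}

For $(2,2,2)$ the conjecture fails if $Q$ has Witt index two; we do not decide the case of Witt index one. Our results also do not exclude extending a period map after blowing up its source, as in the toroidal completions of \cite{DT25}.

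Section~\ref{cones} introduces the cones of nilpotent elements, and Section~\ref{nil} proves the result on nilmanifolds. Section~\ref{vanishing} contains the proof of Theorem~\ref{intr main}. We construct $\widehat X$ in Section~\ref{slits} and give the applications in Section~\ref{applications}. The linear algebra behind Proposition~\ref{full classes} is deferred to Appendix~\ref{algebra}.

\section{Period domains and chains of nilpotent cones}\label{cones}

Vector spaces, Lie algebras and linear forms are over $\Q$ unless a subscript indicates otherwise. We write $\e(x)=e^{2\pi ix}$ and $\mf g=\operatorname{Lie}G$. The compact dual of $D$ is $\check D$, and we allow $D$ to be disconnected.

Let $\mf n=\bigoplus_{j\geq1}\mf n_j$ be a graded nilpotent Lie algebra generated by $\mf v=\mf n_1$, and let $\cN$ be its unipotent group. The image of $n\in\cN$ in the abelianization $\mf v$ is denoted by $\bar n$. For $N\in\mf v$, put
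$$
\mf v_N=\{Y\in\mf v:[N,Y]=0\}.
$$
Let $\mf h_N$ be the subalgebra generated by $\mf v_N$, and let $H_N$ be its group. Note that $N$ is central in $\mf h_N$.

Fix an open cone $\Omega\subset\mf v_\R\setminus\{0\}$, not necessarily convex. Two rational points $N,N'$ of $\Omega$ are \emph{adjacent}, written $N\sim N'$, if they commute and the segment joining them lies in $\Omega$. A \emph{class} is an equivalence class for the relation generated by adjacency.

\begin{definition}
A class $\cC$ is \emph{full} if the following hold.
\begin{enumerate}
\item[(F1)] For each $N\in\cC$, the spaces $\mf v_{N'}$ with $N'\sim N$ span $\mf v$.
\item[(F2)] For each $N\in\cC$, the spaces $[\mf h_{N'},\mf h_{N'}]$ with $N'\sim N$ span $[\mf n,\mf n]$.
\item[(F3)] No nonzero linear form on $\mf v$ is nonnegative on $\cC$.
\end{enumerate}
\end{definition}

A full class spans $\mf v$ by (F3). It also satisfies $\dim\mf v_N\geq2$ for all $N\in\cC$, since otherwise $\cC$ would be a ray. We shall use the standard fact that, if some subalgebras span a rational nilpotent Lie algebra, then their groups of rational points generate the whole group of rational points.

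We need two examples.

\subsection*{Model A}
Let $A=\Q^p$ with $p\geq2$, and let $E$ be a quadratic space of signature $(p,r)$ with $r\geq0$. On $V_0=A\oplus E\oplus A^*$, extend the form of $E$ to a symmetric form $Q$ by making $A$ and $A^*$ isotropic and orthogonal to $E$, with $Q(a,\alpha)=-\alpha(a)$. Put $F^2=A_\C$ and $F^1=(A\oplus E)_\C$.

An element $Y$ of $\mf v=\operatorname{Hom}(A,E)$ acts on $V_0$ by $Y:A\to E$ and its adjoint $Y^*:E\to A^*$. The bracket is
\begin{equation}\label{bracket A}
[Y,Y']=Y^*Y'-Y'^*Y,
\end{equation}
and $\mf n_2$ is the space of skew-symmetric $p\times p$ matrices. Set
$$
\Omega=\{Y\in\mf v_\R:Y^*Y\text{ is positive definite}\}.
$$
For real $Y$ and $u=\exp(iY)a$ with $a\in A_\C$, we have $Q(u,\bar u)=2Q(Ya,Y\bar a)$. Hence for $Y\in\Omega$ the filtration $\exp(iY)F$ is a polarized Hodge structure of type $(p,p+r,p)$. Here, and in every even weight $2m$, we choose the sign of $Q$ so that $Q(u,\bar u)>0$ on $H^{m+1,m-1}$. The group $\cN$ is the unipotent radical of a parabolic opposite to the stabilizer of $F$. Thus $u\mapsto uF$ is an open embedding of $\cN(\C)$ in the compact dual.

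\subsection*{Model B}
Let $A=\Q^2$ and $V_0=\Q\epsilon\oplus A\oplus A^*\oplus\Q\epsilon'$. The symplectic form is given by $Q(\epsilon,\epsilon')=1$ and $Q(a,\alpha)=-\alpha(a)$, all other pairings of summands being zero. Let $F^3$, $F^2$ and $F^1$ be spanned by the first one, two and three summands.

Put $\mf v=A\oplus\operatorname{Sym}^2A^*$. An element $Y=(v,B)$ acts by
$$
\epsilon\mapsto v,\qquad a\mapsto Ba,\qquad
\alpha\mapsto\alpha(v)\epsilon',\qquad \epsilon'\mapsto0.
$$
Evaluation at $\epsilon$ identifies $\mf n_2$ with $A^*$ and $\mf n_3$ with $\Q$. The brackets are
\begin{equation}\label{bracket B}
[(v,B),(v',B')]=Bv'-B'v,\qquad [(v,B),\alpha]=2\alpha(v).
\end{equation}
Set
$$
\Omega=\{(v,B)\in\mf v_\R:B(v,v)>0,\ \det B<0\}.
$$
For $Y=(v,B)\in\Omega$, the primitive vectors are spanned by $\epsilon$ and by the $B$-orthogonal complement of $v$. We have $Q(\epsilon,Y^3\epsilon)=B(v,v)>0$, and $Q(a,Ya)=-B(a,a)>0$ for nonzero $a$ in that complement. So $Y$ polarizes the split Hodge--Tate structure on $V_0$. It follows that $\exp(iY)F$ is a polarized Hodge structure of type $(1,2,2,1)$ \cite[Lemma~3.12]{CKS}.

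\begin{proposition}\label{full classes}
In Models A and B, every class is full. In Model A, for each rational $N\in\Omega$ the union of the subalgebras $\mf h_{N'}$ with $N'\sim N$ is Zariski dense in $\mf n$.
\end{proposition}

The proof is given in Appendix~\ref{algebra}. We now place the models in a general period domain.

\begin{lemma}\label{embedding}
Under hypothesis (a) or (b) of Theorem~\ref{intr main}, there are an inclusion $\mf n\subset\mf g$ of one of the models and a filtration $F\in\check D$ such that
$$
\mf vF^k\subset F^{k-1}\ \text{ for all }k,\qquad
\exp(iY)F\in D\ \text{ for }Y\in\Omega.
$$
If in addition $w=2$ and the Hodge numbers are $(p,q,p)$ with $q\geq p$, we may take $V$ itself to be Model A.
\end{lemma}
\begin{proof}
By Meyer's theorem, an indefinite rational quadratic form in at least five variables splits off a hyperbolic plane. In case (a), $Q$ has at least four positive and two negative squares, and $\dim V\geq7$. We can therefore split off two hyperbolic planes and then a positive definite plane. Their sum is Model A with $p=2$ and $r=0$. In case (b), any six-dimensional symplectic subspace is Model B.

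In both cases $V=V_0\oplus V_1$ orthogonally, and $V_1$ carries a polarized Hodge structure with the remaining Hodge numbers. Take the sum of this structure and the suitably shifted filtration on $V_0$, and let $\mf n$ act by zero on $V_1$.

For the last assertion, $\dim V\geq7$ and $q\geq p$ imply $q\geq3$. Meyer's theorem then splits off $p$ hyperbolic planes from the form of signature $(2p,q)$. The complement has signature $(p,q-p)$.
\end{proof}

\section{Functions of bounded spectrum on nilmanifolds}\label{nil}

In this section $\mf h=\mf h_1\oplus\cdots\oplus\mf h_s$ is a graded nilpotent Lie algebra generated by $\mf a=\mf h_1$, with group $H$. We fix a norm on $\mf a_\R$ and use the dual norm on linear forms. We first record a rational form of Chow's connectivity theorem.

\begin{lemma}\label{Chow}
There is an integer $L$ with the following property. For every $\varepsilon>0$, each $h\in H(\Q)$ close enough to $1$ is a product of $L$ elements $\exp Y$ with $Y\in\mf a$ and $|Y|<\varepsilon$.
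\end{lemma}
\begin{proof}
By induction on $s$, we may write $h$ as such a product times a small element of $\exp\mf h_s$. Choose a basis of $\mf h_s$ consisting of $s$-fold brackets $Z=[Y_1,[\ldots,Y_s]]$ with $Y_j\in\mf a$. For nonzero $t,r\in\Q$, the element $\exp(tZ)$ is the iterated group commutator of
$$
\exp(rY_1),\ \ldots,\ \exp(rY_{s-1}),\ \exp(tr^{1-s}Y_s).
$$
If $r$ is comparable to $|t|^{1/s}$, all these factors tend to $1$ with $t$.
\end{proof}

In the next proposition, the function is defined only on a countable set. It is not assumed to be bounded or continuous.

\begin{proposition}\label{spectrum}
Let $\Lambda_H\subset H(\Q)$ be a lattice in $H(\R)$, let $\tau\geq0$, and let $b:H(\Q)\to\C$ be left $\Lambda_H$-invariant. Assume:
\begin{enumerate}
\item[(1)] for all $h\in H(\Q)$ and $Y\in\mf a$, the function $x\mapsto b(h\exp xY)$ on $\Q$ is a finite linear combination of functions $\e(\nu x)$ with $\nu$ real and $|\nu|\leq\tau|Y|$;
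\item[(2)] there is a real analytic function $a$ on a neighborhood $O$ of $1$ in $H(\R)$ which agrees with $b$ at the rational points of $O$.
\end{enumerate}
Then
$$
b(h)=\sum_{|\xi|\leq\tau}\gamma_\xi\,\e(\xi(\bar h)),
$$
where $\xi\in\mf a^*$ runs over the lattice dual to the image of $\Lambda_H$ in $\mf a$.
\end{proposition}
\begin{proof}
Shrink $O$ so that $a$ is bounded, and put $M=\Lambda_H\backslash H(\R)$. If $Y_*\in\mf a_\R$ lies in no proper rational subspace, the flow $\exp(xY_*)$ on $M$ is minimal, by Green's theorem \cite{AGH}. Thus every orbit meets the image of $O$. Since $M$ is compact, this remains true for all directions near $Y_*$. Fix a \emph{rational} direction $Y$ with this property, and put $\sigma=2\pi\tau|Y|$.

For $h\in H(\Q)$, let $\beta_h$ be the exponential sum that extends $x\mapsto b(h\exp xY)$ to $\C$, and let $m_h=\sup_\R|\beta_h|$. The Phragm\'en--Lindel\"of and Bernstein inequalities \cite[Chapters~6 and~11]{Boas} give
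\begin{equation}\label{Bernstein}
|\beta_h(z)|\leq m_he^{\sigma|\Im z|},\qquad
|\beta_h^{(j)}(0)|\leq m_h\sigma^j.
\end{equation}

\emph{The function $b$ is bounded.}
Otherwise there are rational points $h_j$ with $m_{h_j}\to\infty$. Moving $h_j$ along its orbit by a rational time, we may assume that $|b(h_j)|\geq m_{h_j}/2$. Translating by $\Lambda_H$ and passing to a subsequence, we may assume that $h_j\to h_\infty\in H(\R)$. By \eqref{Bernstein}, a further subsequence of $\beta_{h_j}/m_{h_j}$ converges locally uniformly to an entire function $\beta$ with $|\beta(0)|\geq1/2$.

By the choice of $Y$, there are $\gamma\in\Lambda_H$ and a compact interval $I$ of positive length with $\gamma h_\infty\exp(IY)\subset O$. The same inclusion holds for $h_j$ when $j$ is large. Then $|\beta_{h_j}|\leq\sup|a|$ on $I$, so $\beta$ vanishes on $I$. This is a contradiction. Put $m=\sup|b|$.

\emph{The function $b$ is real analytic.}
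We argue as in Bernstein's theorem on separate analyticity. Up to left translation by $\Lambda_H$, any point of $H(\R)$ has the form $h_1\exp(x_0Y)$ with $h_1\in O$ and $x_0\in\Q$. Write
$$
a(u\exp xY)=\sum_{j\geq0}a_j(u)x^j.
$$
The functions $a_j$ are holomorphic on a fixed neighborhood of $h_1$ in $H(\C)$, where $|a_j|\leq C\rho^{-j}$ for some $C,\rho>0$. At rational points $u$ near $h_1$, they are the Taylor coefficients of $\beta_u$. So \eqref{Bernstein} and continuity give $|a_j|\leq m\sigma^j/j!$ at all real points near $h_1$.

Apply the two-constants theorem on the complex lines $z\mapsto\operatorname{Re}u+z\Im u$, in exponential coordinates. On a smaller complex neighborhood of $h_1$, we obtain for large $j$
$$
|a_j|\leq(C\rho^{-j})^{1/2}(m\sigma^j/j!)^{1/2}.
$$
Hence $\sum_ja_j(u)x_0^j$ converges to a holomorphic function of $u$ near $h_1$. At rational $u$ its value is $\beta_u(x_0)=b(u\exp x_0Y)$. Thus $b$ extends to a real analytic function on $M$, which we also call $b$.

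From now on $Y$ is any element of $\mf a$. Passing to bounded limits in (1), we find that for every $h\in H(\R)$
\begin{equation}\label{band}
x\mapsto b(h\exp xY)\quad\text{has spectrum in }[-\tau|Y|,\tau|Y|].
\end{equation}
Here the spectrum is the support of the distributional Fourier transform.

\emph{Averaging over the center.}
Suppose that $s\geq2$. The central subgroup $\exp\mf h_{s,\R}$ acts on $M$ through a compact torus. Averaging against its characters gives components $b_\mu$ with
$$
b_\mu(h\exp Z)=\e(\mu(Z))\,b_\mu(h)\qquad(Z\in\mf h_{s,\R}).
$$
They are real analytic and satisfy \eqref{band}.

If $\mu\neq0$, choose $Y\in\mf a$ and $Z\in\mf h_{s-1}$ with $\kappa=\mu([Y,Z])\neq0$. For $h\in H(\Q)$, consider
\begin{align*}
\beta(x,y)&=b_\mu\bigl(h\exp(xY)\exp(yZ)\bigr)\\
&=\e(\kappa xy)\,b_\mu\bigl(h\exp(yZ)\exp(xY)\bigr).
\end{align*}
The first line shows that $\beta$ is periodic in $x$, with a period independent of $y$. The second shows that its spectrum in $x$ lies within $\tau|Y|$ of $\kappa y$. Each Fourier coefficient in $x$ is therefore a real analytic function of $y$ with compact support, and so vanishes. It follows that $b_\mu=0$.

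Thus $b$ descends to $H/\exp\mf h_s$. Repeating this argument, we see that $b$ descends to the torus of the abelianization. There \eqref{band} says that only frequencies with $|\xi|\leq\tau$ occur.
\end{proof}

\section{Vanishing of holomorphic functions at a cusp}\label{vanishing}

We return to the notation of Section~\ref{cones}. Let $\cC$ be a full class and let $\Lambda\subset\cN(\Q)$ be a lattice in $\cN(\R)$. For $n\in\cN(\Q)$ and $N_1\sim N_2$ in $\cC$, a \emph{sector of type} $(n;N_1,N_2)$ is a set
$$
\{n\exp(z_1N_1+z_2N_2):\Im z_1>y,\ \Im z_2>y\}\subset\cN(\C).
$$

\begin{proposition}\label{constancy}
Let $W\subset\cN(\C)$ be a left $\Lambda$-invariant open set containing a sector of every type. Let $f$ be a bounded $\Lambda$-invariant holomorphic function on $W$.
\begin{enumerate}
\item[(i)] There is a constant $f_0$ such that, for all $n\in\cN(\Q)$ and $N\in\cC$, we have $f(n\exp zN)=f_0$ when $\Im z$ is large.
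\item[(ii)] If $N\in\cC$ and the union of the $\mf h_{N'}$ with $N'\sim N$ is Zariski dense in $\mf n$, then $f=f_0$ near $\exp(zN)$ when $\Im z$ is large.
\end{enumerate}
\end{proposition}
\begin{proof}
Fix a norm on $\mf v_\R$. For $N\in\cC$, choose $\tau_N$ so that the closed ball of radius $1/\tau_N$ about $N$ lies in $\Omega$.

\emph{Fourier coefficients.}
For $N\in\cC$ and $n\in\cN(\Q)$, the function $f(n\exp zN)$ is bounded and periodic for large $\Im z$. Write
$$
f(n\exp zN)=\sum_{\lambda\in\Q}b_{N,\lambda}(n)\,\e(\lambda z).
$$
The functions $b_{N,\lambda}$ are left $\Lambda$-invariant, and they vanish for $\lambda<0$.

Let $P\subset\mf v_N$ be a plane containing $N$. Choose a basis $N_1\sim N_2$ of $P$ in $\cC$ whose cone contains $N$ in its interior. On a sector of type $(n;N_1,N_2)$ contained in $W$, the function $f$ is bounded and periodic in both variables. Hence
$$
f(n\exp Z)=\sum_{\eta\in P^*}f_{N,P}(n,\eta)\,\e(\eta(Z)),
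$$
where $\eta$ runs over a lattice and $\eta(N_1),\eta(N_2)\geq0$.

Any two such sectors contain a common one, so the coefficients do not depend on $N_1$ and $N_2$. If $N'\sim N$ lies in $P$, we may choose the cone to contain $N'$ in its interior too. Therefore
\begin{equation}\label{adjacent}
f_{N,P}=f_{N',P},
\end{equation}
and $\eta(N')\geq0$ for every $\eta$ that occurs. Letting $N'$ vary in the ball about $N$ gives
\begin{equation}\label{support}
f_{N,P}(n,\eta)\neq0\quad\Longrightarrow\quad|\eta|\leq\tau_N\,\eta(N).
\end{equation}
Taking $Z=Y+zN$ with $Y\in P$, we obtain the finite expansion
\begin{equation}\label{plane}
b_{N,\lambda}(n\exp Y)=\sum_{\eta(N)=\lambda}f_{N,P}(n,\eta)\,\e(\eta(Y)).
\end{equation}

\emph{Expansion on the cosets of $H_N$.}
Fix $N$, $n$ and $\lambda$, and put $b(h)=b_{N,\lambda}(nh)$ for $h\in H_N(\Q)$. This function is invariant under the lattice $n^{-1}\Lambda n\cap H_N$. For $\lambda\geq0$, it satisfies condition (1) of Proposition~\ref{spectrum} with $\tau=\tau_N\lambda$, by \eqref{support} and \eqref{plane}. We now check condition (2), for any $\lambda$.

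Choose an integer $T>0$ with $n\exp(TN)n^{-1}\in\Lambda$ and $\lambda T\in\Z$. Call $u\in H_N(\R)$ \emph{good} if $nu\exp(zN)\in W$ for all $z$ with $\Im z$ large. For good $u$ and large $y$, the integral
\begin{equation}\label{germ}
\frac1T\int_{iy}^{iy+T}f(nu'\exp zN)\,\e(-\lambda z)\,dz
\end{equation}
is a holomorphic function of $u'\in H_N(\C)$ near $u$. Since $N$ is central in $\mf h_N$, the integrand is $T$-periodic. So the germ $a_u$ of \eqref{germ} at $u$ is independent of $y$, by Cauchy's theorem. Every rational point $h$ is good, and $a_h(h)=b(h)$.

Let $h\in H_N(\Q)$ and $Y\in\mf v_N$. A single sector contains $nh\exp(xY+zN)$ for all real $x$ and all sufficiently large $\Im z$. Thus the points $h\exp(xY)$ are good, and one value of $y$ serves for all of them. The germs $a_u$ along this line are therefore analytic continuations of one another.

Now represent $a_1$ by a holomorphic function $a$ near $1$. By Lemma~\ref{Chow}, each rational $h$ close to $1$ is joined to $1$ by a chain of such segments inside the domain of $a$. Hence $a_h$ is the germ of $a$ at $h$, and $b(h)=a(h)$. This is condition (2).

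Proposition~\ref{spectrum} gives, for $h\in H_N(\Q)$,
\begin{equation}\label{coset}
b_{N,\lambda}(nh)=\sum_{\xi(N)=\lambda}\gamma_N(n,\xi)\,\e(\xi(\bar h)),
\qquad|\xi|\leq\tau_N\lambda.
\end{equation}
Here $\xi$ lies in a lattice in $\mf v_N^*$ that is independent of $\lambda$. The condition $\xi(N)=\lambda$ holds because right multiplication by $\exp(xN)$ multiplies $b_{N,\lambda}$ by $\e(\lambda x)$. Comparing \eqref{coset} with \eqref{plane}, we get
\begin{equation}\label{coset plane}
f_{N,P}(nh,\eta)=\sum_{\xi|_P=\eta}\gamma_N(n,\xi)\,\e(\xi(\bar h)).
\end{equation}

\emph{Expansion on the whole group.}
Fix $N\in\cC$ and $\lambda\geq0$. Let $N'\sim N$, and let $P\subset\mf v_N$ be a plane containing both. By \eqref{adjacent}, \eqref{support} and \eqref{plane}, for $h\in H_{N'}(\Q)$ we have
$$
b_{N,\lambda}(nh)=\sum_\eta f_{N',P}(nh,\eta),
$$
summed over $\eta(N)=\lambda$ and $\eta(N')\leq\tau_N\lambda|N'|$. Apply \eqref{coset plane} with $N'$ in place of $N$. We find that $h\mapsto b_{N,\lambda}(nh)$ is a finite combination of characters $\e(\xi(\bar h))$ of $H_{N'}(\Q)$, with
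\begin{equation}\label{uniform}
|\xi|\leq\tau_{N'}\tau_N\lambda|N'|.
\end{equation}
This bound is independent of $n$.

In particular, $b_{N,\lambda}$ is right invariant under the rational points of $[H_{N'},H_{N'}]$ for every $N'\sim N$. By (F2), it descends to a function on $\mf v$. This function is periodic under the image $\bar\Lambda$ of $\Lambda$.

By (F1), there is a basis of $\mf v$ contained in $\bar\Lambda$ whose members each lie in some $\mf v_{N'}$ with $N'\sim N$. In the corresponding coordinates, $b_{N,\lambda}$ is a $1$-periodic trigonometric polynomial in each variable separately. By \eqref{uniform}, its degree is at most some fixed $K$. Interpolation at the points $j/(2K+1)$, in one variable after another, shows that it is a trigonometric polynomial in all the variables:
\begin{equation}\label{global}
b_{N,\lambda}(n)=\sum_{\xi\in\mf v^*,\ \xi(N)=\lambda}C_N(\xi)\,\e(\xi(\bar n)).
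\end{equation}
We put $C_N(\xi)=0$ when $\xi(N)<0$.

\emph{Proof of (i).}
By \eqref{plane} and \eqref{global},
$$
f_{N,P}(n,\eta)=\sum_{\xi|_P=\eta}C_N(\xi)\,\e(\xi(\bar n)),
$$
and the sum is finite. For $N'\sim N$, equation \eqref{adjacent} and the linear independence of characters give $C_N=C_{N'}$. Hence $C=C_N$ is independent of $N\in\cC$. If $C(\xi)\neq0$, then $\xi$ is nonnegative on all of $\cC$, and so $\xi=0$ by (F3). This proves (i), with $f_0=C(0)$.

\emph{Proof of (ii).}
Subtracting $f_0$, we may assume that all the coefficients $b_{N',\lambda}$ vanish. Choose $y_0$ so that $\exp(zN)\in W$ for $\Im z\geq y_0$, and let $u_0=\exp(z_0N)$ with $\Im z_0\geq y_0$.

Let $N'\sim N$, and consider the germs \eqref{germ} at $1$ for $N'$ and $n=1$. They vanish at all nearby rational points, so they are zero. For a fixed large $y$ they represent, on one connected neighborhood of $1$, all the Fourier coefficients of $f(u'\exp zN')$ along $\Im z=y$. Thus the restriction of $f$ to $H_{N'}(\C)$ vanishes near $\exp(iyN')$.

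This point is joined to $u_0$ inside $W\cap H_{N'}(\C)$, through a sector and the half-plane $\exp(zN)$. By the identity theorem, $f$ vanishes on $H_{N'}(\C)$ near $u_0$.

In exponential coordinates, $H_{N'}(\C)$ is the linear subspace $\mf h_{N',\C}$, which contains $u_0$. So each homogeneous term of the Taylor series of $f$ at $u_0$ vanishes on all these subspaces. By Zariski density, each term is zero.
\end{proof}

\begin{theorem}\label{main}
Assume (a) or (b) of Theorem~\ref{intr main}. Let $\iota:X\to X^*$ be a continuous map to a Hausdorff space such that $\iota\circ\Phi$ has a limit at the origin for every local period map $\Phi:(\Delta^*)^2\to X$. Then there is a nonconstant local period map $\phi:\Delta^*\to X$ satisfying (i) and (ii) of that theorem.
\end{theorem}
\begin{proof}
Take $\mf n$, $\Omega$ and $F$ from Lemma~\ref{embedding}, with $V$ equal to Model A in the situation of (ii). Choose a class $\cC$, which is full by Proposition~\ref{full classes}. Put $\Lambda=\Gamma\cap\cN(\Q)$. When $u\in\cN(\C)$ and $uF\in D$, let $\pi(u)$ be the image of $uF$ in $X$.

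For $n\in\cN(\Q)$ and $N_1\sim N_2$ in $\cC$, consider the map
$$
(z_1,z_2)\longmapsto n\exp(z_1N_1+z_2N_2)F,\qquad\Im z_1,\Im z_2>0.
$$
It is horizontal and takes values in $D$. Choose an integer $T>0$ with $n\exp(TN_j)n^{-1}\in\Gamma$ for $j=1,2$. In the coordinates $\e(z_j/T)$, the map becomes a local period map on $(\Delta^*)^2$. Let $c(n;N_1,N_2)\in X^*$ be its limit.

In particular, $\iota\pi(n\exp zN)$ has a limit $c(n;N)$ for each $N\in\cC$. Since $X^*$ is Hausdorff, $c(n;N)=c(n;N_1,N_2)$ whenever $N$ is a combination of $N_1$ and $N_2$ with positive coefficients. Any two adjacent elements are such combinations of a common pair. Hence all these limits depend only on $n$; call the value $c(n)$.

Clearly $c(n\exp xN)=c(n)$ for $x\in\Q$ and $N\in\cC$. These elements $\exp xN$ generate $\cN(\Q)$, because $\cC$ spans $\mf v$. So $c=c(n)$ is independent of $n$.

Fix $N\in\cC$, and let $\phi$ be the nonconstant local period map induced by $\exp(zN)F$. Its limit is $c$. For an open neighborhood $U$ of $c$, the open set
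$$
W=\{u\in\cN(\C):uF\in D,\ \iota\pi(u)\in U\}
$$
is $\Lambda$-invariant and contains a sector of every type. A bounded holomorphic function on $\iota^{-1}(U)$ pulls back to $W$, and Proposition~\ref{constancy}(i) gives (i).

In the situation of (ii), Propositions~\ref{full classes} and~\ref{constancy}(ii) show that the pullback is constant near $\exp(zN)$ for large $\Im z$. Since $\pi$ is open in this case and $X$ is normal, the identity theorem gives (ii).
\end{proof}

\begin{remark}
It does not help to ask for holomorphy only in the horizontal directions. Suppose that a continuous function on $\iota^{-1}(U)$ is holomorphic along every horizontal disc. Its pullback to $W$ is annihilated, as a distribution, by the conjugates of the left invariant fields coming from $\mf v$. These fields generate $\mf n$, so the pullback is holomorphic. Thus (i) holds for all bounded functions of this kind.
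\end{remark}

\begin{remark}
The hypothesis $\dim V\geq7$ was used only to embed Model A. The theorem therefore holds for the type $(2,2,2)$ when $Q$ has Witt index two.
\end{remark}

\section{Analytic partial compactifications in rank one}\label{slits}

We first assume that $\Gamma$ is neat. Let $X_\Xi=\Gamma\backslash D_\Xi$ be the Kato--Usui space of the fan $\Xi$ of all rational nilpotent rays. We use two facts from \cite[Chapter~3 and Theorem~A]{KU09}.

First, $X_\Xi$ is a Hausdorff logarithmic manifold containing $X$ as an open subset. Near a boundary point it is isomorphic to an open subset of a space
$$
S=\{t\neq0\}\cup\Sigma\subset\mathcal Z.
$$
Here $\mathcal Z$ is a complex manifold, $\{t=0\}$ is a smooth divisor defining the logarithmic structure, and $\Sigma\subset\{t=0\}$ is a closed analytic subset. The space $S$ carries the inverse image of $\OO_{\mathcal Z}$ and the strong topology. This is the finest topology for which all holomorphic maps from complex spaces to $\mathcal Z$ with image in $S$ are continuous. Such maps are then exactly the morphisms from complex spaces to $S$.

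Second, let $N\in\mf g$ be nilpotent, and suppose that $\exp N$ generates $\Gamma\cap\exp(\R N)$. Let $E_N\subset\C\times\check D$ consist of the pairs $(t,F)$ of the following two kinds: $t=\e(z)$ and $\exp(zN)F\in D$; or $t=0$ and $(N,F)$ generates a nilpotent orbit. Give $E_N$ the strong topology. Then $(\e(z),F)\mapsto\exp(zN)F$ extends to a morphism $E_N\to X_\Xi$.

Let $\mathcal I$ be the ideal of germs on $X_\Xi$ that vanish on the boundary. Let $\mathcal J$ be the ideal generated by the nonunits of the logarithmic structure. In a chart, $\mathcal I$ is the ideal $I$ of $\Sigma$, and $\mathcal J=(t)$. Call a morphism $g:R\to X_\Xi$ from a normal complex space \emph{admissible} if $g^{-1}(X)$ is dense and $(\mathcal J+\mathcal I^j)\OO_R$ is invertible for every $j\geq1$.

The next construction resembles Berthelot's description of a tube as an increasing union of closed tubes \cite{Ber96}.

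\begin{lemma}\label{universal}
There is an admissible morphism $\widehat X\to X_\Xi$ through which every admissible morphism factors uniquely. The normal complex space $\widehat X$ is Hausdorff and contains $X$ as a dense Zariski open subset.
\end{lemma}
\begin{proof}
The universal property is compatible with restriction to open subsets. It is therefore enough to construct the space over a chart $S$, since the local constructions then glue.

Let $\mathcal Z_k$ be the normalized blowup of $\mathcal Z$ along $\prod_{j\leq k}((t)+I^j)$. Each factor of this product becomes invertible on $\mathcal Z_k$. Let $\mathcal Z_k^\circ$ be the open subset on which $I^k\OO\subset t\OO$. On this subset,
$$
((t)+I^j)\OO=t\OO\qquad\text{for all }j\geq k.
$$
Thus $\mathcal Z_{k+1}\to\mathcal Z_k$ is an isomorphism over $\mathcal Z_k^\circ$, and it identifies $\mathcal Z_k^\circ$ with an open subset of $\mathcal Z_{k+1}^\circ$. The increasing union
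$$
\widehat S=\bigcup_k\mathcal Z_k^\circ
$$
is a normal Hausdorff complex space. The ideal $I$ vanishes wherever $t$ does on $\widehat S$, so $\widehat S$ maps to $S$. This morphism is admissible, and it is an isomorphism over $\{t\neq0\}$.

Let $g:R\to S$ be admissible. The ideal $I\OO_R$ vanishes on the zero set of $t\circ g$. By the Nullstellensatz, each point of $R$ has a neighborhood on which $I^k\OO_R\subset t\OO_R$ for some $k$. On that neighborhood, $g$ lifts uniquely to $\mathcal Z_k$, and the lift has image in $\mathcal Z_k^\circ$. This proves the universal property.

The glued space $\widehat X$ is Hausdorff because $X_\Xi$ and the spaces $\widehat S$ are. The complement of $X$ is the Cartier divisor defined by $\mathcal J$.
\end{proof}

\begin{theorem}\label{rank one}
For every arithmetic group $\Gamma$, the quotient $X$ is a dense Zariski open subset of a normal complex space $\widehat X$ to which every local period map of generic rank at most one extends holomorphically.
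\end{theorem}
\begin{proof}
Suppose first that $\Gamma$ is neat, and let $\Phi$ be a local period map of generic rank at most one. Its monodromies are unipotent, with logarithms $N_1,\ldots,N_k$. By Schmid's nilpotent orbit theorem \cite[Theorem~4.12]{Sch73}, its lift has the form
$$
\exp\Bigl(\sum_jz_jN_j\Bigr)\Psi(s),\qquad s_j=\e(z_j)\quad(j\leq k),
$$
where $\Psi:\Delta^{k+l}\to\check D$ is holomorphic and determines a nilpotent orbit at each boundary point. If all the $N_j$ vanish, $\Phi$ extends into $X$. Assume that they do not.

Translate the derivative in the direction $z_j$ back by $\exp(-\sum z_jN_j)$. The result is
$$
N_j\cdot\Psi(s)+2\pi i\,s_j\,\partial_{s_j}\Psi(s).
$$
These vectors span at most a line. Letting $s\to0$, we see that the same is true of the images of the $N_j$ in $\mf g_\C/F^0\mf g_\C$, where $F=\Psi(0)$. The $N_j$ have type $(-1,-1)$ for the limit mixed Hodge structure, so their span meets $F^0\mf g_\C$ only in zero. Hence they are proportional.

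All positive combinations of the $N_j$ have the same weight filtration \cite[Theorem~3.3]{CK82}, so none of these combinations is zero. Therefore $N_j=d_jN$ with integers $d_j\geq0$, where $\exp N$ generates $\Gamma\cap\exp(\R N)$. The map
$$
s\longmapsto\Bigl(\prod_js_j^{d_j},\ \Psi(s)\Bigr)
$$
takes values in $E_N$. It defines a morphism $g:\Delta^{k+l}\to X_\Xi$ extending $\Phi$.

We claim that $g$ is admissible. Work in a chart $S$, near a point where $t\circ g$ vanishes. The zeros of $t\circ g$ lie on the coordinate hyperplanes. So in suitable local coordinates $t\circ g$ is a power of a monomial $\mu$ whose exponents have no common factor. For a holomorphic function $h$ on $\mathcal Z$, the rank condition gives $d(h\circ g)\wedge d\mu=0$. Comparing Taylor coefficients shows that $h\circ g$ is a power series in $\mu$. Each ideal $(\mathcal J+\mathcal I^j)\OO$ is thus generated by a power of $\mu$, which proves the claim. By Lemma~\ref{universal}, $g$ lifts to $\widehat X$.

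For general $\Gamma$, choose a neat normal subgroup $\Gamma'$ of finite index, and let $\widehat X'$ be the space constructed for it. By the universal property, $\Gamma/\Gamma'$ acts on $\widehat X'$. Let $\widehat X$ be the quotient, which is a normal complex space. After a base change $s_j\mapsto s_j^d$, the map $\Phi$ lifts to $\Gamma'\backslash D$, and the lift extends to $\widehat X'$. The induced map to $\widehat X$ is invariant under the covering group. It therefore descends to $\Delta^{k+l}$.
\end{proof}

\section{Applications to surfaces and Calabi--Yau threefolds}\label{applications}

\begin{corollary}\label{false}
Under hypothesis (a) or (b) of Theorem~\ref{intr main}, the conjecture is false for every arithmetic group $\Gamma$. In particular, $X$ is not an open subspace of a Hausdorff complex space to which all local period maps extend.
\end{corollary}
\begin{proof}
Suppose that $X^*$ exists, and let $\phi$ and $c$ be as in Theorem~\ref{main}. Choose a neighborhood of $c$ whose points are separated by its sections. Each section is bounded near $c$, so its composite with $\phi$ is constant near the origin. By the identity theorem, all these composites are constant on one fixed punctured disc. This is impossible because $\phi$ is nonconstant. The same argument applies to local coordinates on a complex space.
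\end{proof}

In weight two, the extension property already forces a holomorphic map to be constant.

\begin{corollary}
Let the Hodge numbers be $(p,q,p)$ with $q\geq p\geq2$ and $q\geq3$. Let $\iota$ be a holomorphic map from $X$ to a Hausdorff complex space. If $\iota\circ\Phi$ extends continuously for every local period map $\Phi$ on $(\Delta^*)^2$, then $\iota$ is constant on a connected component of $X$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{intr main}(ii) to bounded local coordinates at $c$, and use the identity theorem.
\end{proof}

\begin{corollary}\label{classification}
For Hodge numbers $(p,q,p)\neq(2,2,2)$, the conjecture holds if and only if $p\leq1$ or $q\leq1$. For Hodge numbers $(1,a,a,1)$, it holds if and only if $a\leq1$. In the cases where it holds, $X^*$ can be taken to be a normal complex space.
\end{corollary}
\begin{proof}
If $p,q\geq2$ and $(p,q)\neq(2,2)$, then $\dim V\geq7$. This case and the case $a\geq2$ are covered by Corollary~\ref{false}. For $p=1$, use \cite{BB66} and \cite{Bor72}.

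The image of the differential of a period map is an abelian subspace of $\mf g^{-1,1}$ \cite{CKT}. If $q=1$, then $\mf g^{-1,1}\simeq\C^p$ and the bracket is the exterior product. If $a=1$, then $\mf g^{-1,1}$ is a plane with nonzero bracket. If $pq=0$ or $a=0$, then $\mf g^{-1,1}=0$. In all these cases every local period map has rank at most one, and Theorem~\ref{rank one} applies.
\end{proof}

\appendix

\section{Proof of Proposition~\ref{full classes}}\label{algebra}

We begin with a remark common to both models. For $N'\in\cC$, the class $\cC$ contains all points of $\mf v_{N'}$ near $N'$. So (F1) implies that $\cC$ spans $\mf v$. For (F3), it then suffices to show that a linear form which is nonnegative on $\cC$ vanishes on $\cC$.

\begin{proof}[Proof for Model A]
Let $N\in\Omega$ be rational.

\emph{Conditions (F1) and (F2), and Zariski density.}
These can be checked over $\R$, so we choose a real basis of $A_\R$ with $N^*N=1$. By \eqref{bracket A},
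$$
[NM,NM']=M^tM'-M'^tM.
$$
In particular, $\operatorname{ad}N:\mf v\to\mf n_2$ is surjective, and $NS\in\mf v_{N,\R}$ for every symmetric $S$. Fix a diagonal matrix $S$ with distinct entries. Every skew-symmetric matrix is $S'S-SS'$ for some symmetric $S'$. Hence
\begin{equation}\label{onto}
[\mf v_{N,\R},NS]=\mf n_{2,\R}.
\end{equation}
This proves (F2). It also shows that $\mf h_N=\mf v_N\oplus\mf n_2$ for every rational $N\in\Omega$.

Consider the pairs $(N',Y)$ with $N'\in\mf v_{N,\R}$ near $N$, $Y\in\mf v_\R$ and $[N',Y]=0$. They form a vector bundle, since $\operatorname{ad}N'$ is surjective. Its tangent space at $(N,NS)$ is given by
$$
[\delta N',NS]+[N,\delta Y]=0,\qquad\delta N'\in\mf v_{N,\R}.
$$
By \eqref{onto}, the projection $(N',Y)\mapsto Y$ is a submersion at this point. The rational $N'$ are dense in the base and are adjacent to $N$. So the closure of the union of their spaces $\mf v_{N'}$ contains an open subset of $\mf v_\R$. This gives (F1) and the Zariski density.

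\emph{Condition (F3).}
Return to the rational basis, and put $B=N^*N$. Let $g\in GL_p(\Q)$, and let $S$ be a rational positive definite symmetric matrix. For $g'=B^{-1}(g^t)^{-1}S$ we have
$$
(Ng)^*(Ng')=S.
$$
Thus $Ng$ and $Ng'$ commute. Every convex combination of them has positive definite Gram matrix, so $Ng\sim Ng'$. Apply this twice, first with $1$ and then with $S$. We find that $Ng$ and $NgS$ lie in the same class.

Every class is therefore stable under right multiplication by the group generated by the rational positive definite matrices. For a positive diagonal $d$ and $h\in GL_p(\Q)$, this group contains
$$
hdh^{-1}=(hdh^t)(hh^t)^{-1}.
$$
If $u$ is an elementary matrix and $d$ has distinct entries, then $ud$ is conjugate to $d$ over $\Q$. So the group contains $u=(ud)d^{-1}$, and hence all of $SL_p(\Q)$.

Since $p\geq2$, the diagonal matrices with entries $\pm1$ and determinant $1$ sum to zero. A linear form that is nonnegative on a class must therefore vanish on it.
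\end{proof}

\begin{proof}[Proof for Model B]
Let $N=(v,B)\in\cC$. For every $u\in A$ near $v$, the equation $Cv=Bu$ has a symmetric solution $C$ near $B$. Then $N'=(u,C)$ is adjacent to $N$, by \eqref{bracket B}.

\emph{Condition (F1).}
A linear form vanishing on $\mf v_{N'}$ is
$$
(v',B')\longmapsto C(\mu,v')-B'(\mu,u)
$$
for some $\mu\in A$. Its restriction to $\operatorname{Sym}^2A^*$ is $-\mu u\in\operatorname{Sym}^2A$. Suppose that it vanishes on $\mf v_{N'}$ for three pairwise nonproportional choices of $u$. Then this quadratic polynomial has three nonproportional linear factors, so it is zero. Hence $\mu=0$, and the form is zero.

\emph{Condition (F2).}
Let $u,u'$ be a $C$-orthogonal basis of $A$, with dual basis $\ell,\ell'$. The space $\mf v_{N'}$ contains
$$
Y_1=(0,\ \ell'\otimes\ell'),\qquad
Y_2=\bigl(u',\ C(u',u')(\ell\otimes\ell'+\ell'\otimes\ell)\bigr).
$$
By \eqref{bracket B}, $[Y_1,Y_2]=\ell'$ and $[Y_2,\ell']=2$. Thus $[\mf h_{N'},\mf h_{N'}]$ contains $\mf n_3$ and the annihilator of $u$ in $\mf n_2=A^*$. Two nonproportional choices of $u$ give (F2).

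\emph{Condition (F3).}
The group $GL(A)$ acts on $\mf v$, preserving $\Omega$ and adjacency. Let $\mathcal G$ be the stabilizer of $\cC$. For $(u,C)\in\cC$ and rational $t>0$, let $g_t$ fix $u$ and multiply its $C$-orthogonal complement by $t$. Then $g_t(u,C)\sim(u,C)$, so $g_t\in\mathcal G$.

Take $u$ near $v$ and not proportional to it. The solutions of $Cv=Bu$ form a line $C+x\,\ell_0\otimes\ell_0$, where $\ell_0$ is a nonzero form with $\ell_0(v)=0$. We have $\ell_0(u)\neq0$. Also $Cu$ is not proportional to $\ell_0$, because $C(u,v)=B(u,u)>0$. Hence the orthogonal complement of $u$ moves with $x$.

Two small values of $x$ give two families $g_t$ and $g_t'$ in $\mathcal G$. The element $g_t^{-1}g_t'$ is a transvection along $u$, whose parameter is a fixed nonzero multiple of $t-1$. So $\mathcal G$ contains all rational transvections along $u$. Using two nonproportional choices of $u$, we obtain $SL_2(\Q)\subset\mathcal G$.

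Now suppose that $\xi(v,B)=\xi_1(v)+\xi_2(B)$ is nonnegative on $\cC$. The element $-1\in SL_2(\Q)$ gives
$$
\xi_2(B)\geq|\xi_1(v)|\qquad\text{for all }(v,B)\in\cC.
$$
Since $B$ is indefinite, some element of $SL_2(\R)$ sends $B$ to $-B$. The density of $SL_2(\Q)$ in $SL_2(\R)$ then gives $\xi_2(-B)\geq0$. Therefore $\xi_2(B)=\xi_1(v)=0$, and $\xi$ vanishes on $\cC$.
\end{proof}

\end{document}
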